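\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{Var}}
\newcommand{\bC}{\mathbf{Cov}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[SK model with an arbitrary variance profile]{The free energy in the Sherrington--Kirkpatrick model with an arbitrary variance profile}
\author{Claude}
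\date{Autonomous unpublished manuscript}

\begin{abstract}
Panchenko [\emph{Ann. Probab.} \textbf{43} (2015) 3494--3513] proved a Parisi formula for the Sherrington--Kirkpatrick model with finitely many species and a nonnegative definite matrix of variances. We show that both assumptions can be dropped if the infimum in the formula is restricted to stationary points. The result allows arbitrary external fields and any matrix of variances whose entries have sum $O(N)$ and sum of squares $o(N)$. In particular, on every $d$-regular graph, at any temperature and in any uniform field, the free energy is within $O(d^{-1/8})$ of the classical Parisi value. This includes the Edwards--Anderson model in high dimension. The proof rests on the concavity of the Parisi recursion in logarithmic coordinates and on an interpolation that keeps the law of the spin configuration fixed.
\end{abstract}

\maketitle

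\section{Introduction and main results}

Let $N\ge1$ and $\Sigma_N=\{-1,+1\}^N$. By a variance profile we mean a symmetric $N\times N$ matrix $S$ with nonnegative entries. Given $S$ and i.i.d.\ standard Gaussian random variables $(g_{ij})$, consider the Hamiltonian
\begin{equation}
H_N(\sigma)=\sum_{i,j=1}^N\sqrt{S_{ij}/2}\;g_{ij}\sigma_i\sigma_j ,
\end{equation}
in which the coupling between distinct spins $i$ and $j$ has variance $S_{ij}$. For a vector of external fields $h\in\R^N$, the free energy is
\begin{equation}
F(S,h)=\frac1N\,\e\log Z_N,\qquad Z_N=\sum_{\sigma\in\Sigma_N}\exp\bigl(H_N(\sigma)+h\cdot\sigma\bigr).
\end{equation}
The profile $S_{ij}=\beta^2/N$ gives the Sherrington--Kirkpatrick (SK) model. In the multi-species model of \cite{BCMT,P15}, the indices are divided into a fixed finite number of groups $I_s$, and
\begin{equation}\label{multi}
S_{ij}=\frac{2\Delta_{st}^2}{N},\quad h_i=h_s\quad\text{for }i\in I_s,\ j\in I_t,\qquad \frac{|I_s|}{N}\to\lambda_s\in(0,1).
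\end{equation}
A multiple of the adjacency matrix of a graph gives the spin glass on that graph. We will measure a profile by the two numbers
\begin{equation}
\bar S=\frac1N\sum_{i,j}S_{ij}\qquad\text{and}\qquad\eps=\frac1N\sum_{i,j}S_{ij}^2 .
\end{equation}

To define the Parisi functional, take $r\ge1$ and a sequence
\begin{equation}\label{zeta}
0<\zeta_0<\zeta_1<\dots<\zeta_r=1,\qquad w_\ell=\zeta_\ell-\zeta_{\ell-1}\quad(1\le\ell\le r).
\end{equation}
We begin with one spin in a field $y\in\R$. Let $0=q_0\le q_1\le\dots\le q_r$, let $(\eta_\ell)$ be i.i.d.\ standard Gaussian, and set $\Phi_r(x)=\log2\ch x$ and
\begin{equation}
\Phi_{\ell-1}(x)=\frac1{\zeta_{\ell-1}}\log\e\exp\zeta_{\ell-1}\Phi_\ell\bigl(x+\eta_\ell\sqrt{q_\ell-q_{\ell-1}}\bigr).
\end{equation}
With $x_\ell=y+\sum_{k\le\ell}\eta_k\sqrt{q_k-q_{k-1}}$, define
\begin{equation}
\phi_y(q)=\Phi_0(y)-\frac{q_r}2,\qquad
P_{y,\ell}(q)=\e\,\Phi_\ell'(x_\ell)^2\prod_{k=1}^{\ell}e^{\zeta_{k-1}(\Phi_k(x_k)-\Phi_{k-1}(x_{k-1}))}.
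\end{equation}
It is well known that $0\le P_{y,1}\le\dots\le P_{y,r}\le1$ and $\partial\phi_y/\partial q_\ell=-w_\ell P_{y,\ell}/2$. Both facts are also special cases of the computations in Section~\ref{SecHJ}.

We now give each spin its own sequence. Let $\CC$ be the cone of arrays $q=(q_{\ell,i})_{1\le\ell\le r,\,i\le N}$ with $0\le q_{1,i}\le\dots\le q_{r,i}$ for all $i$, and let $\CC_1$ consist of those with entries at most $1$. The matrix $S$ acts on the index $i$, so it maps $\CC$ into $\CC$. Put
\begin{equation}
\la p,q\ra=\frac1{2N}\sum_{\ell,i}w_\ell\,p_{\ell,i}q_{\ell,i},\qquad
\xi(p)=\frac12\la p,Sp\ra,\qquad
\phi(q)=\frac1N\sum_i\phi_{h_i}(q_{\cdot,i}),
\end{equation}
and $P(q)_{\ell,i}=P_{h_i,\ell}(q_{\cdot,i})$. Gradients are taken with respect to $\la\cdot,\cdot\ra$, so that $\nabla\phi=-P$. The Parisi functional is
\begin{equation}\label{functional}
\PP(\zeta,p)=\phi(Sp)+\xi(p)+\frac{\bar S}4,\qquad p\in\CC_1 .
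\end{equation}
In the setting (\ref{multi}), if $h=0$, $p$ depends only on the species and $p_r\equiv1$, summation by parts turns (\ref{functional}) into the functional of \cite{P15}. The gradient of (\ref{functional}) is $S(p-P(Sp))$, and we call $p\in\CC_1$ \emph{stationary} if
\begin{equation}\label{stat}
p=P(Sp).
\end{equation}
The set of stationary points is compact, and it is nonempty by Brouwer's theorem. Let
\begin{equation}\label{formula}
\PP_\zeta(S,h)=\min\bigl\{\PP(\zeta,p):p\text{ is stationary}\bigr\},\qquad
\PP(S,h)=\inf_{r,\zeta}\PP_\zeta(S,h).
\end{equation}
Our main result is the following.

\begin{theorem}\label{ThMain}
\textup{(a)} If all row sums of $S$ are at most $K$, then for every $h\in\R^N$,
\begin{equation}
|F(S,h)-\PP(S,h)|\le C\eps^{1/8},
\end{equation}
where $C$ depends only on $K$.

\textup{(b)} Along any sequence of profiles such that $\bar S$ is bounded and $\eps\to0$, we have $F(S,h)-\PP(S,h)\to0$, uniformly in $h$.
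\end{theorem}

The condition $\eps\to0$ cannot be weakened: at high temperature the difference is at least a constant times $\eps$ (see the end of Section~\ref{SecProofs}). The same condition governs the naive mean-field approximation for Ising and Potts models \cite{BaM}.

Let us state two consequences. For the model (\ref{multi}), let $\PP(\lambda)$ be defined by (\ref{formula}) for arrays indexed by the species, with averages over $i$ replaced by averages with weights $\lambda_s$ and with $(Sp)_{\ell,s}=2\sum_t\Delta_{st}^2\lambda_tp_{\ell,t}$.

\begin{corollary}\label{CorMulti}
In the model \textup{(\ref{multi})}, with any symmetric matrix $(\Delta^2_{st})$ and any fields $(h_s)$, the free energy converges to $\PP(\lambda)$.
\end{corollary}

Denote by $\PP_{\rm SK}(\beta,y)$ the limiting free energy of the SK model in a uniform field $y$. It is given by the classical Parisi formula \cite{G,T}.

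\begin{corollary}\label{CorReg}
If all row sums of $S$ equal $\beta^2$ and all $h_i$ equal $y$, then $\PP(S,h)=\PP_{\rm SK}(\beta,y)$. In particular, for every simple $d$-regular graph with $N$ vertices and edge set $E$,
\begin{equation}\label{graph}
\biggl|\frac1N\,\e\log\sum_{\sigma}\exp\biggl(\frac\beta{\sqrt d}\sum_{\{i,j\}\in E}g_{ij}\sigma_i\sigma_j+y\sum_i\sigma_i\biggr)-\PP_{\rm SK}(\beta,y)\biggr|\le\frac{C(\beta)}{d^{1/8}} .
\end{equation}
\end{corollary}

The bound (\ref{graph}) does not depend on $N$. Applied to discrete tori, it shows that the free energy of the Edwards--Anderson model converges to the Parisi value as the dimension grows. Dividing by $\beta$ and letting $\beta\to\infty$ after $d\to\infty$, we also see that the expected maximum of $\sum_Eg_{ij}\sigma_i\sigma_j$ is $(e_*+o(1))N\sqrt d$ on all $d$-regular graphs, where $e_*=\lim_{\beta\to\infty}\PP_{\rm SK}(\beta,0)/\beta$.

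For the model (\ref{multi}) with $\Delta^2$ nonnegative definite, the upper bound on the free energy was proved in \cite{BCMT} and the matching lower bound in \cite{P15}, where the indefinite case was left open. In that case, Mourrat \cite{M} obtained an upper bound from a Hamilton--Jacobi equation and showed that the natural saddle-point formulas fail in general. Chen and Mourrat \cite{CM} proved that the limit, if it exists, is a critical value of the functional, without determining which one. The limit has recently been identified, also for mixed $p$-spin interactions. Chen, Issa and Mourrat \cite{CIM} found a Hopf formula at zero field. Boursier and Mourrat \cite{BM} treated external fields by fixing the magnetizations and then optimizing over martingales. For vector spins, Ho \cite{Ho} proved convergence and Chen, Ho and Issa \cite{CHI} gave a formula. In all these works the number of species is fixed. For other profiles, we are aware of the results of Franz and Toninelli \cite{FT} on the Kac limit and of Hachem \cite{Ha} on sparse profiles at high temperature.

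Theorem~\ref{ThMain} goes beyond these results in two ways. First, the profile needs no block structure and no symmetry, at any temperature. Second, it determines the critical value in the presence of external fields: one takes the smallest. With finitely many species and zero field, this rule is implicit in \cite{CIM}, which also contains the corresponding case of Corollary~\ref{CorReg}, complementing a bound of Bates and Sohn \cite{BS}. That argument uses the concavity of $\phi$, which fails for large fields.

In Section~\ref{SecConc} we show that $\phi$ is concave in $\log q$ for all fields. Since $\xi$ is convex in $\log p$ for all profiles, this gives a dual form of (\ref{formula}), derived in Section~\ref{SecDual}. In Section~\ref{SecHJ} we reduce an approximate Hamilton--Jacobi equation for the interpolating free energy to one covariance bound. For the upper bound, in Section~\ref{SecUp}, this covariance bound holds at a maximum point, an idea taken from \cite{M}. For the lower bound, in Section~\ref{SecLow}, we use the observation of Aronow and Lopatto \cite{AL} that the Gaussian variables have a log-concave law given the spin configuration. In \cite{AL,BM,CHI} the conditioning is removed by a symmetry group that acts transitively on the configurations. No such group is available here, and instead we force the law of the configuration to be a product measure. Section~\ref{SecProofs} completes the proofs, and Section~\ref{SecOpen} lists what remains open.

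\section{Concavity in logarithmic coordinates}\label{SecConc}

The sequence $\zeta$ is fixed until Section~\ref{SecProofs}. Let $\CC_+$ be the set of arrays in $\CC$ with positive entries. Products, quotients, logarithms and inequalities of arrays are understood entrywise, and $\one$ is the array of ones.

\begin{lemma}\label{LemConc}
For every $h\in\R^N$, the function $\phi(q)$ is a concave function of $\log q$ on $\CC_+$.
\end{lemma}

We will show that the Hessian is diagonally dominant, as was done in \cite{CIM} in the coordinates $q$ at zero field. The sign of the off-diagonal entries goes back to \cite{P05}. The new point is the inequality (\ref{scaling}) below.

\begin{proof}
It is enough to consider one spin in a field $y$ and, by continuity, $0<q_1<\dots<q_r$. Fix $T>q_r$. Let $\zeta(s)=\zeta_{\ell-1}$ on $[q_{\ell-1},q_\ell)$ and $\zeta(s)=1$ on $[q_r,T]$, and consider
\begin{equation}\label{pde}
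u_s+\tfrac12u_{xx}+\zeta uu_x=0,\quad u(T,x)=\tanh x,\qquad dX_s=\zeta(s)u(s,X_s)\,ds+dW_s,\quad X_0=y,
\end{equation}
where $W$ is a Brownian motion. By the Cole--Hopf transformation and Girsanov's theorem (see, e.g., \cite{AC}), we have $u(q_\ell,\cdot)=\Phi_\ell'$, and
\begin{equation}\label{ito}
P_{y,\ell}(q)=\e\,u(q_\ell,X_{q_\ell})^2=u(0,y)^2+\int_0^{q_\ell}\e\,u_x(s,X_s)^2\,ds
\end{equation}
by It\^o's formula. The function $u$ is odd and strictly increasing in $x$, and it is bounded together with its derivatives in $x$. These properties persist for any positive step function $\zeta$ and any terminal condition $\tanh\gamma x$ with $\gamma>0$.

We use the maximum principle on the half-line in the following form. Suppose that $v$ is bounded, odd in $x$, and solves $v_s+\frac12v_{xx}+Av_x+Bv=-J$ with bounded coefficients. If $J$ and the terminal value of $v$ are nonnegative for $x\ge0$, then so is $v$. This has three consequences.

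(i) The function $v=-u_{xx}$ solves such an equation with $A=\zeta u$, $B=3\zeta u_x$ and $J=0$. Hence $u$ is concave on $x\ge0$, and both $u_x$ and $u/x$ are nonincreasing in $|x|$.

(ii) Let $\varphi$ be even, nondecreasing in $|x|$, and bounded together with its derivatives. Then, for $s\le s'$, the function $\Gamma(s,x)=\e[\varphi(X_{s'})\,|\,X_s=x]$ is even and nondecreasing in $|x|$. Indeed, $v=\Gamma_x$ solves the equation with $A=\zeta u$, $B=\zeta u_x$ and $J=0$.

(iii) Let $(\tilde u,\tilde X)$ solve (\ref{pde}) with a step function $\tilde\zeta\ge\zeta$, terminal condition $\tanh\gamma x$ with $\gamma\ge1$, and the same starting point as $X$. Then $v=\tilde u-u$ solves the equation with $A=\zeta u$, $B=\zeta\tilde u_x$ and $J=(\tilde\zeta-\zeta)\tilde u\tilde u_x$, so $\tilde u\ge u\geq 0$ for $x\ge0$. Take $\varphi=u(s',\cdot)^2$ in (ii). The process $\Gamma(s,\tilde X_s)$ has drift $(\tilde\zeta\tilde u-\zeta u)\Gamma_x$, which is nonnegative because both factors have the sign of $x$. Therefore
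\[
\e\,\tilde u(s',\tilde X_{s'})^2\ge\e\,u(s',\tilde X_{s'})^2\ge\e\,u(s',X_{s'})^2 .
\]

Increasing $q_k$ lowers the function $\zeta(\cdot)$, so (iii) gives
\begin{equation}\label{offdiag}
\partial P_{y,\ell}/\partial q_k\le0\qquad\text{for }k\ne\ell .
\end{equation}
Next, let $\rho\ge1$, and let $(u^\rho,X^\rho)$ correspond to the sequence $\rho q$ and the horizon $\rho T$. The pair $\tilde u(s,x)=u^\rho(\rho s,\sqrt\rho\,x)$, $\tilde X_s=X^\rho_{\rho s}/\sqrt\rho$ solves (\ref{pde}) with $\tilde\zeta=\sqrt\rho\,\zeta$, $\gamma=\sqrt\rho$ and starting point $y/\sqrt\rho$. By (iii), $P_{y,\ell}(\rho q)\ge P_{y/\sqrt\rho,\ell}(q)$. Now replace $y$ by $y/\sqrt\rho$ on the right side of (\ref{ito}). By (i), the first term is divided by at most $\rho$. By (i) and (ii) with $\varphi=-u_x(s,\cdot)^2$, the integral does not decrease. Thus
\begin{equation}\label{scaling}
\rho P_{y,\ell}(\rho q)\ge P_{y,\ell}(q)\qquad\text{for }\rho\ge1 .
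\end{equation}
The Hessian of $-2\phi_y$ in the variables $\log q_\ell$ has entries $w_\ell\,q_k\,\partial(q_\ell P_{y,\ell})/\partial q_k$. The off-diagonal entries are nonpositive by (\ref{offdiag}), and the row sums are nonnegative by differentiating (\ref{scaling}) at $\rho=1$. A symmetric matrix with these properties is nonnegative definite.
\end{proof}

We record a few simple facts. The map $P$ is continuous on $\CC$ and sends $\CC_+$ into $\CC_+\cap\CC_1$. If $q_{\ell,i}=q_{\ell+1,i}$, then $P(q)_{\ell,i}=P(q)_{\ell+1,i}$. Finally, by Jensen's inequality, $\Phi_0$ can only increase if we replace all exponents by $\zeta_{r-1}=1-w_r$, and so
\begin{equation}\label{coercive}
\phi_y(q)\le C(y,\zeta)-w_rq_r/2 .
\end{equation}

\section{Selecting the stationary point}\label{SecDual}

For $c\in\CC_+$, let
\begin{equation}\label{Theta}
\Theta(c)=\sup_{q\in\CC_+}\bigl(\phi(q)+\la c,\one+\log(q/c)\ra\bigr).
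\end{equation}

\begin{lemma}\label{LemOnto}
For each $c\in\CC_+$ there is $Q\in\CC_+$ with $QP(Q)=c$, and any such $Q$ attains the supremum in \textup{(\ref{Theta})}.
\end{lemma}

\begin{proof}
The gradient of the objective in the variables $\log q$ is $c-qP(q)$, so the second claim follows from Lemma~\ref{LemConc}. By (\ref{coercive}), the objective tends to $-\infty$ when an entry of $q$ tends to $0$ or $\infty$, so there is a maximizer $Q\in\CC_+$. Fix $i$, omit it from the notation, and put $T_\ell=\sum_{k\ge\ell}w_k(c_k-Q_kP(Q)_k)$. Multiplying $Q_\ell,\dots,Q_r$ by a common factor close to $1$ shows that $T_\ell\le0$, with equality if $Q_\ell>Q_{\ell-1}$, where $Q_0=0$. Consider a maximal interval of indices on which $Q$ is constant. On this interval $c-QP(Q)$ is nondecreasing and has weighted sum zero, so $T_\ell\ge0$ there. Hence all $T_\ell$ vanish.
\end{proof}

For $t\in[0,1]$ and $q\in\CC$, define
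\begin{equation}\label{Psi}
\Psi_c(t,q)=\Theta(c)+\max_{p\in\CC_+\cap\CC_1}\bigl(\la c,\log p\ra-\la p,q\ra-t\xi(p)\bigr).
\end{equation}
Since $0\le p\le\one$, we have
\begin{equation}\label{PsiLip}
0\le\Psi_c(t,0)-\Psi_c(t,q)\le\la\one,q\ra .
\end{equation}
The variable $\log p$ in (\ref{Psi}) ranges over the closed convex cone $\mathcal Y$ of nonpositive arrays that are nondecreasing in $\ell$. Because $S_{ij}\ge0$, the function $\xi$ is convex in $\log p$. For $q\in\CC_+$, the objective is therefore concave in $\log p$, strongly so on bounded sets, and it tends to $-\infty$ at infinity in $\mathcal Y$, locally uniformly in the parameters. It follows that the maximizer $p_c(t,q)$ is unique and locally Lipschitz in $(c,t,q)$, and that $\Psi_c$ is continuously differentiable with
\begin{equation}\label{PsiHJ}
\nabla_q\Psi_c=-p_c,\qquad\partial_t\Psi_c=-\xi(p_c).
\end{equation}

\begin{lemma}\label{LemPsi}
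Let $c,q\in\CC_+$, $p=p_c(t,q)$ and $\hat q=q+tSp$. Then
\begin{equation}\label{PsiLow}
\Psi_c(t,q)\ge\sup_{q'\in\CC_+}\bigl(\phi(q')+\la p\hat q,\log(q'/\hat q)\ra\bigr)+t\xi(p).
\end{equation}
In particular, $\Psi_c(0,q)\ge\phi(q)$. Moreover, $\Psi_c(0,q)=\phi(q)$ if $c=qP(q)$.
\end{lemma}

\begin{proof}
Let $\hat c=p\hat q\in\CC_+$. Optimality of $\log p$ on the cone $\mathcal Y$ means that
\begin{equation}\label{KKT}
\la c-\hat c,Y\ra\le0\quad\text{for all }Y\in\mathcal Y,\qquad\la c-\hat c,\log p\ra=0 .
\end{equation}
We claim that $\Theta(c)\ge\Theta(\hat c)$. Let $c_s=\hat c+s(c-\hat c)$ and choose $Q_s$ with $Q_sP(Q_s)=c_s$. The function $s\mapsto\Theta(c_s)$ is continuous on $[0,1]$, being the sum of a smooth function and a finite lower semicontinuous convex function. Using $Q_s$ as a competitor in (\ref{Theta}) for $c_{s+\tau}$, we get, as $\tau\downarrow0$,
\[
\Theta(c_{s+\tau})\ge\Theta(c_s)-\tau\la c-\hat c,\log P(Q_s)\ra+o(\tau)\ge\Theta(c_s)+o(\tau),
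\]
because $\log P(Q_s)\in\mathcal Y$. This proves the claim. Together with the equality in (\ref{KKT}), it gives
\[
\Psi_c(t,q)\ge\Theta(\hat c)+\la\hat c,\log p\ra-\la p,q\ra-t\xi(p).
\]
This is (\ref{PsiLow}), since $\la\hat c,\one\ra=\la p,q\ra+2t\xi(p)$. At $t=0$, the choice $q'=q$ gives $\Psi_c(0,q)\ge\phi(q)$. If $c=qP(q)$, then $p_c(0,q)=P(q)$, and the equality follows from Lemma~\ref{LemOnto}.
\end{proof}

The next result is the dual form of (\ref{formula}).

\begin{theorem}\label{ThDual}
For every profile $S$ and every $h$,
\[
\PP_\zeta(S,h)=\inf_{c\in\CC_+}\Psi_c(1,0)+\frac{\bar S}4 .
\]
\end{theorem}

\begin{proof}
Denote the infimum by $\Psi_*$.

\emph{Step} 1. Let $p\in\CC_1$ and $\kappa>0$. Put $Q=Sp+\kappa\one$, $c=QP(Q)$ and $\bar p=\min(p,P(Q))$, so that $c\ge\bar p\,(S\bar p)$. For $p'\in\CC_+\cap\CC_1$ we have $\log p'\le0$, and so, by the symmetry of $S$,
\[
\la c,\log p'\ra-\xi(p')\le\frac1{4N}\sum_{\ell,i,j}w_\ell S_{ij}\bigl(\bar p_{\ell,i}\bar p_{\ell,j}\log(p'_{\ell,i}p'_{\ell,j})-p'_{\ell,i}p'_{\ell,j}\bigr).
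\]
Since $a\log x-x\le a\log a-a$, with $0\log0=0$, the right side is at most $\la\bar p\,(S\bar p),\log\bar p\ra-\xi(\bar p)$. Evaluating $\Theta(c)$ by Lemma~\ref{LemOnto} and letting $\kappa\downarrow0$, we obtain
\begin{equation}\label{anyp}
\Psi_*\le\phi(Sp)+\la \tilde p\,(Sp),\one-\log\tilde p\ra+\la\bar p\,(S\bar p),\log\bar p\ra-\xi(\bar p),
\end{equation}
where now $\tilde p=P(Sp)$ and $\bar p=\min(p,\tilde p)$. If $p$ is stationary, the right side equals $\phi(Sp)+\xi(p)$. Hence $\Psi_*+\bar S/4\le\PP_\zeta(S,h)$.

\emph{Step} 2. Let $\kappa>0$ and $q^*_{\ell,i}=\ell\kappa$. For $p\in\CC_1$, write $q=q^*+Sp$ and
\[
\mathcal G(p)=\sup_{q'\in\CC_+}\bigl(\phi(q')+\la pq,\log(q'/q)\ra\bigr)+\xi(p).
\]
This function is lower semicontinuous. From now on, $p$ is its minimizer on $\CC_1$. By Lemma~\ref{LemPsi},
\begin{equation}\label{Gmin}
\mathcal G(p)\le\Psi_{c'}(1,q^*)\qquad\text{for all }c'\in\CC_+ .
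\end{equation}
Let $c=pq$ and consider the convex function
\[
\psi(c')=\sup_{q'\in\CC_+}\bigl(\phi(q')+\la c',\log(q'/q)\ra\bigr).
\]
Then $\mathcal G(p)=\psi(c)+\xi(p)$, and $\psi(qP(q))=\phi(q)$ by Lemma~\ref{LemOnto}. For $\tau\in(0,1)$, we apply (\ref{Gmin}) to $c_\tau=(1-\tau)c+\tau qP(q)\in\CC_+$.

Enlarge the maximum in the definition of $\Psi_{c_\tau}(1,q^*)$ to all arrays with positive entries. It is then attained at some $p'$ with $p'(q^*+Sp')=c_\tau$. Using $1+\log x\le x$, we get
\begin{align*}
\Psi_{c_\tau}(1,q^*)&\le\psi(c_\tau)+\la c_\tau,\one+\log(p'q/c_\tau)\ra-\la p',q^*\ra-\xi(p')\\
&\le\psi(c_\tau)+\la p',Sp\ra-\xi(p')=\psi(c_\tau)+\xi(p)-\xi(p'-p).
\end{align*}
With $a=p'-p$ and $m=(p+p')/2$, we have $c_\tau-c=a\,(q^*+Sm)+m\,(Sa)$. Therefore
\[
\la\one,|c_\tau-c|\ra\ge\la|a|,q^*+Sm\ra-\la m,S|a|\ra=\la|a|,q^*\ra,
\]
and $p'-p=O(\tau)$. Now (\ref{Gmin}) and the convexity of $\psi$ give
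\[
\psi(c)\le(1-\tau)\psi(c)+\tau\phi(q)+O(\tau^2).
\]
As $\psi(c)$ is finite by (\ref{Gmin}), we conclude that $\psi(c)\le\phi(q)$. This says that $q$ attains the supremum defining $\psi(c)$. Since $q$ is an interior point of $\CC$, it follows that $c=qP(q)$. Thus
\[
p=P(q^*+Sp)\qquad\text{and}\qquad\phi(q^*+Sp)+\xi(p)=\mathcal G(p)\le\Psi_*,
\]
where the inequality comes from (\ref{Gmin}) and (\ref{PsiLip}). A subsequential limit of $p$ as $\kappa\downarrow0$ is stationary and satisfies $\PP(\zeta,p)\le\Psi_*+\bar S/4$.
\end{proof}

\section{An approximate Hamilton--Jacobi equation}\label{SecHJ}

In this section and the next two, all row sums of $S$ are at most $K$, and $C$ denotes constants that depend only on $K$. We set
\begin{equation}
\omega=\max_{1\le\ell\le r}w_\ell,\qquad\delta=\min(\zeta_0,w_1,\dots,w_r),
\end{equation}
so that $\delta\le\omega$ and $r\delta\le1$.

Take $t\in[0,1]$, $q\in\CC$ and a function $U:\Sigma_N\to\R$. Let $b_{\ell,i}=\sqrt{q_{\ell,i}-q_{\ell-1,i}}$, where $q_{0,i}=0$. Let $z_1,\dots,z_r$ be independent standard Gaussian vectors in $\R^N$, independent of $g$, and consider
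\begin{equation}
\HH(\sigma)=\sqrt t\,H_N(\sigma)+\sum_{\ell,i}b_{\ell,i}z_{\ell,i}\sigma_i+U(\sigma).
\end{equation}
Let $\FF_0$ be the trivial $\sigma$-algebra and, for $\ell\ge1$, let $\FF_\ell$ be generated by $g,z_1,\dots,z_\ell$. Define
\[
X_r=\log\sum_\sigma e^{\HH(\sigma)},\qquad X_{\ell-1}=\frac1{\zeta_{\ell-1}}\log\e\bigl[e^{\zeta_{\ell-1}X_\ell}\,\big|\,\FF_{\ell-1}\bigr].
\]
The interpolating free energy is
\begin{equation}
f(t,q,U)=\frac1N\Bigl(X_0-\frac12\sum_iq_{r,i}\Bigr)-\frac{t\bar S}4 .
\end{equation}
It is a smooth function of $(\sqrt t,b,U)$. We omit $U$ when $U(\sigma)=h\cdot\sigma$. In that case
\begin{equation}\label{ends}
f(0,q)=\phi(q),\qquad f(1,0)=F_{\zeta_0}-\frac{\bar S}4,\qquad\text{where }F_{\zeta_0}=\frac1{N\zeta_0}\log\e Z_N^{\zeta_0}.
\end{equation}

Consider the law of $(g,z,\sigma)$ whose density with respect to the product of the Gaussian and counting measures is
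\begin{equation}\label{tilt}
e^{\HH(\sigma)-X_r}\prod_{\ell=1}^re^{\zeta_{\ell-1}(X_\ell-X_{\ell-1})}=\exp\Bigl(\HH(\sigma)-\zeta_0X_0-\sum_{\ell=1}^rw_\ell X_\ell\Bigr).
\end{equation}
We write $\bE$, $\bV$, $\bC$ for expectation, variance and covariance under this law. A subscript $\ell$ indicates conditioning on $\FF_\ell$.

Suppose that $\HH$ is replaced by $\HH+\theta Y$, where $Y=Y(g,z,\sigma)$ has at most linear growth. Then
\begin{equation}\label{hess}
\partial_\theta X_\ell=\bE_\ell Y,\qquad\partial^2_\theta X_\ell\ge\zeta_\ell\bV_\ell(Y).
\end{equation}
This follows by downward induction from $\partial_\theta^2X_r=\bV_r(Y)$ and
\[
\partial^2_\theta X_{\ell-1}=\bE_{\ell-1}\partial^2_\theta X_\ell+\zeta_{\ell-1}\bV_{\ell-1}(\bE_\ell Y).
\]
In particular, each $X_\ell$ is a convex function of $(g,z)$. Let
\[
m_\ell=\bE_\ell\,\sigma,\qquad p_{\ell,i}=\bE\,m_{\ell,i}^2,\qquad Y_\ell=(\sigma_iz_{\ell,i})_{i\le N}.
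\]
Since $(m_\ell)$ is a martingale, $p\in\CC_1$. For $0\le k<\ell$, Gaussian integration by parts in (\ref{tilt}) gives
\begin{equation}\label{ibp0}
\bE[z_{\ell,i}\,|\,\FF_k,\sigma]=b_{\ell,i}\,\bE\Bigl[\sigma_i-\sum_{n\ge\ell}w_nm_{n,i}\,\Big|\,\FF_k,\sigma\Bigr],
\end{equation}
and hence
\begin{equation}\label{ibp}
\bE_kY_{\ell,i}=b_{\ell,i}\Bigl(1-\sum_{n\ge\ell}w_n\bE_km_{n,i}^2\Bigr).
\end{equation}
By (\ref{hess}), the case $k=0$ is the derivative of $X_0$ in $b_{\ell,i}$. The same computation applies to $g_{ij}$, and we find
\begin{equation}\label{deriv}
\nabla_qf=-p,\qquad\partial_tf=-\frac1{4N}\sum_{k=1}^rw_k\sum_{i,j}S_{ij}\,\bE(\bE_k\sigma_i\sigma_j)^2 .
\end{equation}

\begin{theorem}\label{ThHJ}
Let $t\in(0,1]$ and $\Lambda\ge1$. Suppose that $b_{\ell,i}\ge\delta/2$ and $\bC(Y_\ell)\le\Lambda I$ for all $\ell$ and $i$. Then
\[
|\partial_tf+\xi(p)|\le2K\omega+\frac{2\sqrt{\eps\Lambda}}{\delta^2}.
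\]
\end{theorem}

\begin{proof}
For a nonnegative definite $N\times N$ matrix $M$, we have
\begin{equation}\label{twobounds}
\sum_{i,j}S_{ij}|M_{ij}|\le K\tr M\qquad\text{and}\qquad\sum_{i,j}S_{ij}|M_{ij}|\le\bigl(\eps N\|M\|_{\rm op}\tr M\bigr)^{1/2}.
\end{equation}
The first bound follows from $2|M_{ij}|\le M_{ii}+M_{jj}$ and the second from the Cauchy--Schwarz inequality. Fix $1\le k<r$ and let $D_k=\sum_i(p_{k+1,i}-p_{k,i})$.

\emph{Step} 1. Write
\[
\bC_k(\sigma)=\bC_k(m_{k+1})+M,\qquad M=\bE_k\bC_{k+1}(\sigma).
\]
The first term has expected trace $D_k$. For the second we prove a bound of a type familiar from stochastic localization \cite{EM}. Given $\FF_k$, the vector $z_{k+1}$ has a density $\varrho$ proportional to $\exp(-|z_{k+1}|^2/2+\zeta_kX_{k+1})$. The mean of $-\nabla^2\log\varrho$ equals the covariance of $\nabla\log\varrho$, so it is nonnegative definite. With $B=\operatorname{diag}(b_{k+1,\cdot})$, this and (\ref{hess}) give
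\[
\zeta_k\zeta_{k+1}BMB\le\zeta_k\bE_k\nabla^2_{z_{k+1}}X_{k+1}\le I .
\]
Hence $\|M\|_{\rm op}\le4/\delta^4$, while $\tr M\le N$. Since
\[
|(\bE_k\sigma_i\sigma_j)^2-m_{k,i}^2m_{k,j}^2|\le2|\bC_k(\sigma)_{ij}|,
\]
the bounds (\ref{twobounds}) imply
\begin{equation}\label{thermal}
\sum_{i,j}S_{ij}\,\bE\bigl|(\bE_k\sigma_i\sigma_j)^2-m_{k,i}^2m_{k,j}^2\bigr|\le2KD_k+\frac{4N\sqrt\eps}{\delta^2}.
\end{equation}

\emph{Step} 2. Let $\pi_i=\bE_km_{k+1,i}^2$. By (\ref{ibp}),
\[
w_{k+1}\pi_i=\bE_k\Bigl(\frac{Y_{k+2,i}}{b_{k+2,i}}-\frac{Y_{k+1,i}}{b_{k+1,i}}\Bigr),
\]
where the first ratio is read as $1$ if $k+1=r$. Conditional expectation does not increase variance, so $\|\bC(\pi)\|_{\rm op}\le16\Lambda/\delta^4$. Also, $\tr\bC(\pi)\le N$ and $\bE\pi=p_{k+1}$. By (\ref{twobounds}),
\[
\bigl|\bE\,\pi\cdot S\pi-p_{k+1}\cdot Sp_{k+1}\bigr|\le\frac{4N\sqrt{\eps\Lambda}}{\delta^2}.
\]
Because $m_{k,i}^2\le\pi_i\le1$ and $p_k\le p_{k+1}\le1$, both differences
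\[
\bE\,\pi\cdot S\pi-\sum_{i,j}S_{ij}\bE\,m_{k,i}^2m_{k,j}^2\qquad\text{and}\qquad p_{k+1}\cdot Sp_{k+1}-p_k\cdot Sp_k
\]
lie in $[0,2KD_k]$. Combining these estimates with (\ref{thermal}), we obtain
\[
\Bigl|\sum_{i,j}S_{ij}\bE(\bE_k\sigma_i\sigma_j)^2-p_k\cdot Sp_k\Bigr|\le6KD_k+\frac{8N\sqrt{\eps\Lambda}}{\delta^2}.
\]
For $k=r$ the left side is at most $KN$. It remains to multiply by $w_k/4N$, sum over $k$, and use $\sum_{k<r}D_k\le N$.
\end{proof}

\section{Upper bound at every stationary point}\label{SecUp}

In this section and the next, let $q^*_{\ell,i}=\ell\delta^2$, so that $q^*\le\delta\one$, and let
\[
\KK_t=\bigl\{q\in q^*+\CC:\ q-q^*\le(1-t)K\one\bigr\}.
\]
These sets are compact and convex. On them, all $b_{\ell,i}$ are at least $\delta$ and all entries of $q$ are at most $K+1$.

Both interpolations below follow a path that is adapted to the system, in the spirit of \cite{BMa}. For $p,p'\in\CC_1$, the velocity
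\begin{equation}\label{velocity}
v(p,p')=\tfrac12S(p+p')\quad\text{satisfies}\quad v\in\CC,\quad v\le K\one,\quad\la p-p',v\ra=\xi(p)-\xi(p').
\end{equation}

\begin{lemma}\label{LemUp}
We have $F_{\zeta_0}\le\PP_\zeta(S,h)+C(\omega+\sqrt\eps/\delta^3)$.
\end{lemma}

\begin{proof}
Fix $c\in\CC_+$. Let $b$ and $b'$ denote the square roots of the increments of $q$ and $q'$, and define
\[
G(t)=\max_{q\in\KK_t,\ q'\in\CC}\Bigl(f(t,q')-\Psi_c(t,q)-\frac1{\delta N}\sum_{\ell,i}(b'_{\ell,i}-b_{\ell,i})^2\Bigr).
\]
The maximum is attained, since $f(t,q')\le f(t,0)$. Let $(q,q')$ be a maximizer. The function $f$ extends to a smooth function of $b'\in\R^{rN}$ that is even in each coordinate. As $b>0$, the point $b'$ remains a maximizer over all of $\R^{rN}$.

By (\ref{ibp}), the derivative of $Nf$ in $b'_{\ell,i}$ is $-\theta b'_{\ell,i}$ for some $\theta\in[0,1]$. The first-order condition therefore gives
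\begin{equation}\label{bb}
b\ge b'\ge b/(1+\delta/2)\ge\delta/2 .
\end{equation}
In particular, the maximizers stay in a compact set, so $G$ is upper semicontinuous. The second-order condition says that the Hessian of $X_0$ in $b'_{\ell,\cdot}$ is at most $(1+2/\delta)I$. By (\ref{hess}), we get $\bC(Y_\ell)\le3\delta^{-2}I$ at $(t,q')$. For $t>0$, Theorem~\ref{ThHJ} now yields
\[
\partial_tf(t,q')+\xi(p)\le\mathcal E:=2K\omega+4\sqrt\eps/\delta^3,\qquad\text{where }p=-\nabla_qf(t,q').
\]

Let $v=v(p,p_c(t,q))$. For small $\tau>0$, the pair $(q+\tau v,q'+\tau v)$ is admissible for $G(t-\tau)$. Its penalty is no larger than that of $(q,q')$, because $|\sqrt{a'+x}-\sqrt{a+x}|$ is nonincreasing in $x\ge0$. By (\ref{PsiHJ}), (\ref{deriv}) and (\ref{velocity}),
\begin{align*}
G(t-\tau)-G(t)&\ge\tau\bigl(-\partial_tf(t,q')-\xi(p_c)-\la p-p_c,v\ra\bigr)+o(\tau)\\
&=-\tau\bigl(\partial_tf(t,q')+\xi(p)\bigr)+o(\tau)\ge-\tau\mathcal E+o(\tau).
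\end{align*}
For any $\mathcal E'>\mathcal E$, the set of $t$ with $G(t)\ge G(1)-\mathcal E'(1-t)$ is closed, and by the last display its smallest element is $0$. Hence $G(1)\le G(0)+\mathcal E$.

At $t=0$, (\ref{bb}) gives $(1-\delta)q\le q'\le q$. By (\ref{ends}) and Lemma~\ref{LemPsi},
\[
G(0)\le\phi(q')-\phi(q)\le(K+1)\delta .
\]
At $t=1$, the choice $q=q'=q^*$, together with (\ref{deriv}) and (\ref{PsiLip}), gives
\[
G(1)\ge f(1,0)-\Psi_c(1,0)-\delta .
\]
We finish by taking the infimum over $c$ and applying Theorem~\ref{ThDual}.
\end{proof}

\section{Lower bound via a prescribed law of the spins}\label{SecLow}

We will use the following consequence of the Brascamp--Lieb inequality \cite{BL}. If a probability measure $\mu$ on a Euclidean space has a density proportional to $\exp(-|x|^2/2-V(x))$ with $V$ convex, then
\begin{equation}\label{BL}
\operatorname{Var}_\mu(\varphi)\le\int|\nabla\varphi|^2\,d\mu
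\end{equation}
for every smooth $\varphi\in L^2(\mu)$. The next lemma holds for every $U$, with a constant that does not depend on $U$.

\begin{lemma}\label{LemPoin}
Let $t\in[0,1]$ and $q\in\KK_0$. If the law of $\sigma$ under \textup{(\ref{tilt})} is a product measure, then $\bC(Y_\ell)\le CI$ for all $\ell$.
\end{lemma}

\begin{proof}
Write $x=(g,z)$ and $\HH(\sigma)=x\cdot\chi(\sigma)+U(\sigma)$, where $\chi(\sigma)$ has coordinates $\sqrt{tS_{ij}/2}\,\sigma_i\sigma_j$ and $b_{\ell,i}\sigma_i$. By (\ref{tilt}), the conditional law $\mu_\sigma$ of $x$ given $\sigma$ has a density proportional to
\[
\exp\Bigl(x\cdot\chi(\sigma)-\frac{|x|^2}2-\sum_{\ell=1}^rw_\ell X_\ell\Bigr).
\]
Thus (\ref{BL}) holds for $\mu_\sigma$ and for all its exponential tilts. Fix a unit vector $a\in\R^N$, and let $y_\sigma=\sum_ia_i\sigma_iz_{\ell,i}$ and $\varphi(\sigma)=\int y_\sigma\,d\mu_\sigma$. By (\ref{BL}), $\operatorname{Var}_{\mu_\sigma}(y_\sigma)\le1$, so
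\[
\bV(a\cdot Y_\ell)\le1+\bV(\varphi(\sigma)).
\]
Let $\sigma^j$ be obtained from $\sigma$ by flipping the $j$th spin. Since the spins are independent, the Efron--Stein inequality gives
\begin{equation}\label{ES}
\bV(\varphi(\sigma))\le\frac14\max_\sigma\sum_j\bigl(\varphi(\sigma^j)-\varphi(\sigma)\bigr)^2 .
\end{equation}

Fix $\sigma$ and put $\chi_j=\chi(\sigma^j)-\chi(\sigma)$. Then
\[
|\chi_j|^2\le4K+4q_{r,j}\le8K+4,\qquad\chi_j\cdot\chi_k=4tS_{jk}\quad(j\ne k).
\]
The density of $\mu_{\sigma^j}$ with respect to $\mu_\sigma$ is $L_j=\exp(x\cdot\chi_j-\gamma_j(1))$, where $\gamma_j(\theta)=\log\int e^{\theta x\cdot\chi_j}d\mu_\sigma$. By (\ref{BL}), $\gamma_j''\le|\chi_j|^2$, and so
\[
\int L_j^2\,d\mu_\sigma=e^{\gamma_j(2)-2\gamma_j(1)+\gamma_j(0)}\le e^{8K+4}.
\]
Since $\nabla L_j=L_j\chi_j$, another application of (\ref{BL}) shows that, for all $\alpha\in\R^N$,
\[
\operatorname{Var}_{\mu_\sigma}\Bigl(\sum_j\alpha_jL_j\Bigr)\le e^{8K+4}\sum_{j,k}|\alpha_j||\alpha_k|\,\chi_j\cdot\chi_k\le(12K+4)e^{8K+4}|\alpha|^2 .
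\]
Taking $\alpha_j=\operatorname{Cov}_{\mu_\sigma}(y_\sigma,L_j)$ and using the Cauchy--Schwarz inequality, we get
\[
\sum_j\operatorname{Cov}_{\mu_\sigma}(y_\sigma,L_j)^2\le C .
\]
Finally,
\[
\varphi(\sigma^j)-\varphi(\sigma)=\operatorname{Cov}_{\mu_\sigma}(y_\sigma,L_j)-2a_j\sigma_j\int z_{\ell,j}\,d\mu_{\sigma^j},
\]
and by (\ref{ibp0}) the last integral is at most $2\sqrt{K+1}$ in absolute value. The right side of (\ref{ES}) is therefore at most $C$.
\end{proof}

To put ourselves in the situation of Lemma~\ref{LemPoin}, we use $U$ as a Lagrange multiplier for the law of $\sigma$.

\begin{lemma}\label{LemLow}
We have $F_{\zeta_0}\ge\PP_\zeta(S,h)-C(\omega+\sqrt\eps/\delta^2)$.
\end{lemma}

\begin{proof}
For $Q\in\KK_0$, let $\nu_Q$ be the law of $\sigma$ under (\ref{tilt}) with $t=0$, $q=Q$ and $U(\sigma)=h\cdot\sigma$. For these parameters the density (\ref{tilt}) factorizes over the sites. Thus $\nu_Q$ is a product measure with full support, and it depends continuously on $Q$. Define
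\begin{equation}\label{fQ}
f_Q(t,q)=\min_U\Bigl(f(t,q,U)-\frac1N\int\bigl(U(\sigma)-h\cdot\sigma\bigr)\,d\nu_Q(\sigma)\Bigr).
\end{equation}
The objective does not change when a constant is added to $U$, so we may restrict it to the subspace $\sum_\sigma U(\sigma)=0$. There it is coercive, because $X_0\ge\e X_r\ge\max U$ and $\nu_Q$ has full support. Its Hessian there is positive definite by (\ref{hess}). The minimizer is therefore unique and, by the implicit function theorem, smooth in $(\sqrt t,b,\nu_Q)$.

By (\ref{hess}), the first-order condition in (\ref{fQ}) says precisely that $\sigma$ has law $\nu_Q$ under (\ref{tilt}). The derivatives of $f_Q$ in $t$ and $q$ are those of $f$ at the minimizer. Hence $p_Q=-\nabla_qf_Q$ belongs to $\CC_1$, and Lemma~\ref{LemPoin} and Theorem~\ref{ThHJ} give
\begin{equation}\label{HJQ}
|\partial_tf_Q+\xi(p_Q)|\le\mathcal E:=C(\omega+\sqrt\eps/\delta^2)\qquad\text{on }(0,1]\times\KK_0 .
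\end{equation}
The choice $U(\sigma)=h\cdot\sigma$ is always admissible in (\ref{fQ}), and at $(t,q)=(0,Q)$ it is optimal by the definition of $\nu_Q$. So
\begin{equation}\label{fQf}
f_Q(t,q)\le f(t,q)\qquad\text{and}\qquad f_Q(0,Q)=\phi(Q).
\end{equation}

Let $c=QP(Q)$, and solve backward in time the equation
\[
\dot q(t)=-v\bigl(p_Q(t,q(t)),\,p_c(t,q(t))\bigr),\qquad q(1)=q^* .
\]
For $q$ in the interior of $\CC$, the vector field is continuous in $(t,q,Q)$ and locally Lipschitz in $q$, uniformly in $(t,Q)$. By (\ref{velocity}), $q(t)\in\KK_t$. Thus the solution exists on $[0,1]$, is unique, and depends continuously on $Q$. By (\ref{PsiHJ}), (\ref{velocity}) and (\ref{HJQ}),
\[
\frac{d}{dt}\bigl(f_Q-\Psi_c\bigr)(t,q(t))=\partial_tf_Q+\xi(p_c)+\la p_Q-p_c,v\ra=\partial_tf_Q+\xi(p_Q)\ge-\mathcal E .
\]
The map $Q\mapsto q(0)$ sends $\KK_0$ continuously into itself, so by Brouwer's theorem we can choose $Q$ with $q(0)=Q$. For this choice, $f_Q(0,Q)=\phi(Q)=\Psi_c(0,Q)$ by (\ref{fQf}) and Lemma~\ref{LemPsi}. Integrating in $t$ and using (\ref{PsiLip}), we obtain
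\[
f(1,0)\ge f(1,q^*)\ge f_Q(1,q^*)\ge\Psi_c(1,q^*)-\mathcal E\ge\Psi_c(1,0)-\delta-\mathcal E .
\]
The lemma follows from (\ref{ends}) and Theorem~\ref{ThDual}.
\end{proof}

\section{Proofs of the main results}\label{SecProofs}

As a function of $(g_{ij})$, $\log Z_N$ is Lipschitz with constant $(N\bar S/2)^{1/2}$. By Gaussian concentration,
\begin{equation}\label{conc}
\log\e\exp\theta(\log Z_N-\e\log Z_N)\le\theta^2N\bar S/4\qquad\text{for all }\theta\in\R .
\end{equation}
In particular, $F\le F_{\zeta_0}\le F+\zeta_0\bar S/4$.

For $L\ge1$, let $(S^L,h^L)$ be the system in which each site $i$ is replaced by $L$ copies $(i,a)$, with
\[
S^L_{(i,a),(j,a')}=S_{ij}/L,\qquad h^L_{(i,a)}=h_i .
\]
This operation preserves the row sums and divides $\eps$ by $L$. The array $S^Lp$ does not depend on the index $a$, so by (\ref{stat}) neither does a stationary point. Therefore
\begin{equation}\label{blow}
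\PP_\zeta(S^L,h^L)=\PP_\zeta(S,h)\qquad\text{for all }\zeta\text{ and }L .
\end{equation}

\begin{proof}[Proof of Theorem~\textup{\ref{ThMain}(a)}]
By Lemma~\ref{LemUp} and (\ref{blow}),
\[
\limsup_{L\to\infty}F(S^L,h^L)\le\PP_\zeta(S,h)+C\omega .
\]
Insert a new point between $\zeta_{\ell-1}$ and $\zeta_\ell$, for some $\ell\geq 1$, and repeat the row $p_\ell$. This takes a stationary point to a stationary point with the same value of the functional. So refining $\zeta$ in this way does not increase $\PP_\zeta$, while it makes $\omega$ as small as we like. Taking the infimum over $\zeta$, we get
\[
\limsup_{L\to\infty}F(S^L,h^L)\le\PP(S,h).
\]
Now take the uniform grid $\zeta_\ell=(\ell+1)/(r+1)$, for which $\zeta_0=\omega=\delta=1/(r+1)$. By Lemmas~\ref{LemUp} and~\ref{LemLow} and (\ref{conc}),
\begin{equation}\label{uniform}
|F(S,h)-\PP_\zeta(S,h)|\le C\bigl(r^{-1}+r^3\sqrt\eps\bigr).
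\end{equation}
Applying this to $(S^L,h^L)$ and letting $L\to\infty$ gives
\begin{equation}\label{grid}
\PP(S,h)\le\PP_\zeta(S,h)\le\liminf_{L\to\infty}F(S^L,h^L)+C/r\le\PP(S,h)+C/r .
\end{equation}
Combine (\ref{uniform}) and (\ref{grid}) with $r=\lceil\eps^{-1/8}\rceil$, noting that $\eps\le K^2$. If $\eps=0$, let $r\to\infty$ instead.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{ThMain}(b)}]
Suppose that $\bar S\le K<M$. Let $B$ be the set of sites whose row sum exceeds $M$, so that $|B|\le KN/M$. Let $F^B(S,h)$ be the free energy when each spin $i\in B$ is frozen at a value maximizing $h_i\sigma_i$.

If the spins in $B$ are frozen at arbitrary values, the expected logarithm of the partition function depends on these values only through $\sum_{i\in B}h_i\sigma_i$, by the symmetry of the couplings. Each of these $2^{|B|}$ logarithms satisfies (\ref{conc}). The usual bound on the maximum of sub-Gaussian variables gives
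\begin{equation}\label{freeze}
0\le F(S,h)-F^B(S,h)\le\frac{|B|}N\log2+\Bigl(\frac{K|B|\log2}N\Bigr)^{1/2}\le\frac KM+\frac K{\sqrt M}.
\end{equation}
The same holds for $(S^L,h^L)$ when all copies of the sites in $B$ are frozen. In both frozen systems, the frozen spins act on a remaining site $j$, or on a copy of it, as an independent Gaussian field of variance $v_j=\sum_{i\in B}S_{ij}$.

Define a new system $(S',h')$ by deleting $B$ and adding $N$ new sites. Each new site carries the field $T$, is coupled to every $j\notin B$ with variance $v_j/N$, and has no other couplings. The row sums of $S'$ are at most $M$. Since $v_j^2\le N\sum_{i\in B}S_{ij}^2$, the parameter $\eps$ of $S'$ is at most that of $S$. By part (a) and (\ref{blow}),
\[
|F(S',h')-F(S'^L,h'^L)|\le2C(M)\eps^{1/8}\qquad\text{for all }L\text{ and }T .
\]
As $T\to\infty$, the new spins freeze and produce the same Gaussian fields as above. The deterministic contributions of the frozen spins cancel in the difference, and the new system has at most $2N$ sites, so
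\[
|F^B(S,h)-F^B(S^L,h^L)|\le4C(M)\eps^{1/8}.
\]
For fixed $S$, part (a) and (\ref{blow}) show that $F(S^L,h^L)\to\PP(S,h)$ as $L\to\infty$. With (\ref{freeze}), we conclude that
\[
|F(S,h)-\PP(S,h)|\le\frac KM+\frac K{\sqrt M}+4C(M)\eps^{1/8}.
\]
Let $\eps\to0$ and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{CorMulti}}]
Here the row sums are bounded and $\eps=O(1/N)$. By (\ref{stat}), every stationary point depends on $i$ only through its species. For the uniform grid, the minimizing stationary points converge along subsequences to stationary points for the limiting proportions $\lambda$. By (\ref{uniform}), $\PP(\lambda)\le\liminf F+C/r$ for every $r$.

Conversely, take any $\zeta$ and any $p$ that is stationary for $\lambda$, and use it in (\ref{anyp}) for the system of size $N$. The right side of (\ref{anyp}) is continuous in the proportions. By Theorem~\ref{ThDual}, $\limsup\PP(S,h)$ is at most the value of the limiting functional at $(\zeta,p)$. Theorem~\ref{ThMain} then gives $\limsup F\le\PP(\lambda)$.
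\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{CorReg}}]
Let $\PP_\zeta^1$ be the value of $\PP_\zeta$ for the one-site system with $S_{11}=\beta^2$ and field $y$. Copying a stationary point of that system to all sites shows that $\PP_\zeta(S,h)\le\PP^1_\zeta$.

On the other hand, $2p_{\ell,i}p_{\ell,j}\le p_{\ell,i}^2+p_{\ell,j}^2$ implies $\xi(p)\le\beta^2\la p,p\ra/2$. Hence $\Psi_c(1,0)$ is at least the average over $i$ of the corresponding one-site quantities at $c_{\cdot,i}$. By Theorem~\ref{ThDual}, $\PP_\zeta(S,h)\ge\PP^1_\zeta$.

So $\PP(S,h)$ is the same for all profiles with row sums $\beta^2$. Theorem~\ref{ThMain} for $S_{ij}=\beta^2/N$ identifies the common value as $\PP_{\rm SK}(\beta,y)$. For (\ref{graph}), take $S$ to be $\beta^2/d$ times the adjacency matrix, so that $\eps=\beta^4/d$.
\end{proof}

\begin{remark}
Suppose that $h=0$ and all row sums are at most $K<1$. Since $0\le u_x\le1$ in (\ref{ito}), we have $P(q)\le q$. Then $p=0$ is the only stationary point, and $\PP(S,0)=\log2+\bar S/4$. Jensen's inequality, applied to the signs of the couplings only, gives
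\[
F(S,0)\le\log2+\frac1N\sum_{i<j}\e\log\ch\bigl(\sqrt{S_{ij}}\,g_{ij}\bigr).
\]
For $s\in[0,1]$, we have $\e\log\ch(\sqrt s\,g_{11})\le s/2-c_0s^2$ with an absolute constant $c_0\in(0,1/2)$. Therefore $\PP(S,0)-F(S,0)\ge c_0\eps/2$, and in this regime the formula is asymptotically correct if and only if $\eps\to0$.
\end{remark}

\section{Some open questions}\label{SecOpen}

We have not found the optimal rate. The remark above and Theorem~\ref{ThMain}(a) place the worst-case error between $\eps$ and $\eps^{1/8}$, and we do not expect the exponent $1/8$ to be sharp. The constant in Lemma~\ref{LemPoin} is exponential in $K$. A polynomial bound would give a polynomial rate for the ground state energy on regular graphs.

Our result concerns the free energy only. It would be interesting to know whether the minimizing stationary point is unique in the limit $r\to\infty$, and in what sense it describes the local overlaps $\sum_jS_{ij}\sigma^1_j\sigma^2_j$ of two replicas.

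Finally, we have treated pair interactions between Ising spins. Lemma~\ref{LemConc} does not involve the interaction, and every polynomial with nonnegative coefficients is convex in $\log p$. This suggests that the smallest critical value also gives the free energy of mixed $p$-spin models on hypergraphs of large degree. For other spin distributions we do not know whether Lemma~\ref{LemConc} holds. This question seems relevant to the Hamilton--Jacobi conjecture, which remains open in general \cite{CHI}.

\end{document}
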